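\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\TT}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ls}{\lesssim}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{A single stable commuting basis for all adaptive finite element spaces\\
in $H^1$, $\bm H(\mathrm{curl})$, and $\bm H(\mathrm{div})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
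\maketitle

\begin{abstract}
Fix a Lipschitz polyhedron of arbitrary topology in $\R^n$, $n\ge2$, an initial mesh, and a polynomial degree. We construct one basis for each space of the de Rham complex such that: 1) on every conforming mesh produced by newest-vertex bisection, however strongly graded, the Lagrange, N\'ed\'elec, and Raviart--Thomas spaces are spanned by subsets of these fixed bases; 2) the gradient, curl, and divergence map each basis function to zero or to a multiple of another one; 3) the basis functions and their duals are locally supported; 4) they are Riesz bases of $L^2$, of the energy spaces, and of a range of fractional Sobolev spaces, and unconditional bases in a range of $L^q$ spaces. Thus all adaptive finite element de Rham complexes are diagonalized simultaneously and stably. As consequences, we obtain: i) locally supported divergence-free and curl-free wavelet Riesz bases on arbitrary Lipschitz polyhedra; ii) uniformly bounded projectors onto all the adaptive spaces that commute with the derivative and with each other; and iii) one sequence of coefficients that gives the best-approximation error on every mesh, and one diagonal matrix that preconditions the stiffness matrix on every mesh.
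\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a Lipschitz polyhedron, $\T$ a tetrahedral mesh of $\Omega$, and $p\ge0$. Write $V^0(\T),\dots,V^3(\T)$ for the Lagrange space of degree $p+1$ and the N\'ed\'elec, Raviart--Thomas, and broken polynomial spaces of degree $p$. The analysis of these spaces rests on projectors that make the following diagram commute:
\begin{equation}\label{eq:diagram}
\begin{array}{ccccccc}
H^1(\Omega)&\xrightarrow{\ \nabla\ }&\bm H(\mathrm{curl},\Omega)&\xrightarrow{\ \nabla\times\ }&\bm H(\mathrm{div},\Omega)&\xrightarrow{\ \nabla\cdot\ }&L^2(\Omega)\\
\big\downarrow\Pi_\T&&\big\downarrow\Pi_\T&&\big\downarrow\Pi_\T&&\big\downarrow\Pi_\T\\
V^0(\T)&\xrightarrow{\ \nabla\ }&V^1(\T)&\xrightarrow{\ \nabla\times\ }&V^2(\T)&\xrightarrow{\ \nabla\cdot\ }&V^3(\T).
\end{array}
\end{equation}
Chaumont-Frelet and Vohral\'ik \cite{CV} formulate seven requirements on the vertical arrows and meet all of them in $\bm H(\mathrm{curl})$, following \cite{EGSV} in $\bm H(\mathrm{div})$. One of their motivations is the theory of adaptive methods.

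Each of these requirements concerns one mesh. An adaptive method, however, ranges over the set $\TT$ of all conforming meshes that bisection can produce from an initial mesh. Its analysis compares such meshes through their coarsest common refinement $\T\vee\T'$ and their finest common coarsening $\T\wedge\T'$. It is then natural to ask for uniformly bounded projectors in \eqref{eq:diagram} with
\begin{equation}\label{eq:lattice}
\Pi_\T\Pi_{\T'}=\Pi_{\T\wedge\T'}\qquad\forall\,\T,\T'\in\TT.
\end{equation}
In adaptive wavelet methods \cite{CDD}, the analogue of \eqref{eq:lattice} is automatic, because all trial spaces are spanned by subsets of one Riesz basis. The theory of adaptive finite elements \cite{BDD,DKS} has been built without such a basis. We ask whether one exists, for the whole complex. It should:
\begin{enumerate}
\item\label{p1} contain a basis of $V^k(\T)$ for \emph{every} $\T\in\TT$, while being independent of $\T$;
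\item\label{p2} \emph{diagonalize} the horizontal arrows in \eqref{eq:diagram};
\item\label{p3} consist of \emph{locally supported} functions with locally supported duals;
\item\label{p4} be a \emph{Riesz basis} of $L^2$ and, after scaling, of the spaces in the first row of \eqref{eq:diagram}.
\end{enumerate}

Several lines of work bear on this question. Bounded commuting projectors on a given mesh are constructed in \cite{Sch,CW,FW,EG,AG,EGSV,CV,EGPV,EGP}; they are not designed to satisfy \eqref{eq:lattice}. The hierarchical basis of Yserentant \cite{Yse} has property~\ref{p1} but not property~\ref{p4}. For Lagrange elements, it can be stabilized by subtracting coarser functions, see \cite{CDP,VW,DS} for uniform refinement and \cite{AH} for a given sequence of local refinements. The closest result is that of Feischl \cite{Fei}, who builds Riesz bases adapted to one given sequence of bisection meshes, for scalar spaces and under an additional grading condition; see also the discussion in \cite[Section~6]{Gan}. We know of no basis with properties~\ref{p1} and~\ref{p4}, even in $H^1$.

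Property~\ref{p2} is a separate and older problem, since together with properties~\ref{p3} and~\ref{p4} it yields divergence-free wavelets. These were constructed on $\R^n$ by Lemari\'e-Rieusset \cite{LR}, and on cubes and certain images of cubes by Urban \cite{Urb} and Stevenson \cite{Ste16}, in each case from a tensor-product structure. On general meshes, adaptive multigrid theory \cite{HWZ} provides stable but redundant decompositions, and the operator-adapted wavelets of \cite{BOD} are not locally supported. To our knowledge, locally supported divergence-free Riesz bases were not available on general three-dimensional polyhedra, even for uniform refinement.

Our main result, Theorem~\ref{thm:basis}, is that a basis with properties~\ref{p1}--\ref{p4} exists. It holds in every dimension $n\ge2$, for every degree and topology, and with no condition on the grading. Theorem~\ref{thm:divfree} deduces the divergence-free and curl-free wavelets, and Theorem~\ref{thm:adapt} deduces \eqref{eq:lattice} and its consequences for adaptive methods.

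The new ingredient is Theorem~\ref{thm:Q}. It provides a local commuting projector onto a \emph{uniform} mesh that preserves integrals and maps \emph{every} adaptive space into itself. The remaining steps adapt known ideas. We correct a hierarchical basis by a projector as in \cite{CDP,VW}, make the projectors nested through an infinite product over widely spaced levels as in \cite{Fei}, and derive norm equivalences from Jackson and Bernstein inequalities as in \cite{Dah}.

Section~\ref{sec:set} introduces the notation and Section~\ref{sec:main} states the results. Section~\ref{sec:wp} shows that the basis is well defined, and Sections~\ref{sec:Q}--\ref{sec:cons} contain the proofs. Appendix~\ref{app} constructs the auxiliary projector from which we start.

\section{Setting and notation}\label{sec:set}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected polyhedral domain whose boundary is locally a Lipschitz graph. We write $A\ls B$ if $A\le CB$, and $A\approx B$ if also $B\ls A$. Constants may depend on $\Omega$, the initial mesh, the degree $p$, and the exponents $s_0,q_0,q$ below. They never depend on the refined mesh or on the generation.

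\subsection{Sobolev spaces}

We use differential $k$-forms, $0\le k\le n$, with exterior derivative $d$ and its formal adjoint $\delta$. The $L^2(\Omega)$ scalar product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$, and a star denotes the $L^2$ adjoint. We treat two cases at once. In the \emph{natural case}, $X^k$ is the space of $k$-forms $u\in L^2$ with $du\in L^2$. In the \emph{essential case}, $X^k$ is the subspace of those forms with vanishing trace on $\partial\Omega$. For $n=3$, these are the spaces in the first row of \eqref{eq:diagram}, without or with boundary conditions.

For $|s|<1/2$, we norm $H^s=H^s(\Omega)$ by $\|u\|_s:=\|(-\Delta_{\rm D})^{s/2}u\|$, where the Dirichlet Laplacian acts componentwise. Recall that
\begin{equation}\label{eq:interp}
H^s=[L^2,H^1_0]_s=[L^2,H^1]_s,\qquad H^{-s}=(H^s)',\qquad 0<s<1/2.
\end{equation}

\subsection{Bisection meshes}\label{sec:mesh}

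Let $\T_0$ be a conforming simplicial mesh of $\Omega$, labeled for newest-vertex bisection. Let $\T_j$ arise from $\T_{j-1}$ by bisecting every element once. We make the usual assumption that all $\T_j$ are conforming. It holds under the matching condition on $\T_0$, which can always be arranged by an initial refinement \cite{Ste08}. Elements of $\T_j$ are said to have \emph{generation} $j$. They are uniformly shape-regular, with diameter $h_K\approx h_j:=2^{-j/n}$. We denote by $\TT$ the set of all conforming meshes obtained from $\T_0$ by finitely many bisections.

Let $\V_j$, $j\ge1$, be the set of vertices of $\T_j$ that are not vertices of $\T_{j-1}$. Each $a\in\V_j$ is the midpoint of an edge of $\T_{j-1}$. The elements of $\T_{j-1}$ containing this edge form the \emph{patch} of $a$, and $\omega_a$ is their union. Since $\T_j$ is conforming, all of them are bisected at $a$. Hence the patches of the vertices in $\V_j$ partition $\T_{j-1}$.

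For $\T\in\TT$, let $\V(\T)$ be the set of its vertices that are not vertices of $\T_0$. By conformity, the elements in the patch of $a$ have all been bisected in $\T$ if $a\in\V(\T)$, and none has been bisected otherwise. So $\V(\T)$ contains, with each vertex $a$, the vertices whose insertion created the elements in the patch of $a$. Conversely, every finite set with this property is $\V(\T)$ for a unique $\T\in\TT$. Indeed, insert its vertices in order of generation; each insertion bisects all the elements around one edge and so preserves conformity. Intersections and unions of such sets are again such sets, and they define $\T\wedge\T'$ and $\T\vee\T'$.

Let $K\in\T_j$. We say that $\T\in\TT$ \emph{resolves} $K$ if $K$ is a union of elements of $\T$. Otherwise, $K$ is strictly contained in an element of $\T$. There is a coarsest mesh $\T[K]\in\TT$ that resolves $K$. It is a coarsening of $\T_j$ and has $K$ as an element.

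Finally, we have
\begin{equation}\label{eq:grading}
h_{K'}\ls h_K+\dist(K,K')\qquad\forall K,K'\in\T,\ \forall\,\T\in\TT.
\end{equation}
To see this, take the continuous piecewise affine function whose value at each vertex is the largest diameter of an adjacent element. By shape regularity, it is comparable to $h_K$ on $K$ and has a bounded gradient. It is therefore uniformly Lipschitz on $\Omega$.

\subsection{Piecewise polynomial spaces and canonical projectors}

Fix $p\ge0$. With the trimmed polynomial spaces of \cite{AFW06}, set
\[
V^k(\T):=\{u\in X^k;\ u|_K\in\mathcal P^-_{p+1}\Lambda^k(K)\ \ \forall K\in\T\},\qquad V_j^k:=V^k(\T_j).
\]
We omit $k$ when it plays no role. These spaces grow under refinement and form subcomplexes of $(X^k,d)$. The dimensions of their cohomology spaces do not depend on $\T$, see \cite{AFW06,AFW10,CW}.

The degrees of freedom of $V_j$ are moments of traces on the subsimplices of $\T_j$. The basis function dual to a degree of freedom on the subsimplex $f$ is supported in the elements containing $f$. Let $I_j$ be the associated canonical projector. It is defined on smooth forms and on every $V(\T)$, acts elementwise, commutes with $d$, and satisfies $\|I_ju\|_{L^\infty(K)}\ls\|u\|_{L^\infty(K)}$ for $K\in\T_j$. If $u\in V(\T)$, then $I_ju=u$ on the elements of $\T$ of generation at most $j$. Every other element of $\T$ lies in an element of $\T_j$. Hence
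\begin{equation}\label{eq:Iinv}
I_jV(\T)\subset V(\T)\cap V_j=V(\T\wedge\T_j).
\end{equation}
Besides the elementwise inverse inequalities, we use that piecewise polynomials $u$ of fixed degree on $\T_j$ satisfy
\begin{equation}\label{eq:inverse}
\|u\|_s\ls h_j^{-s}\|u\|,\qquad 0\le s<1/2.
\end{equation}

\subsection{Local operators}

We call an operator $L$ \emph{$j$-local} if $Lu(x)=\int_\Omega\kappa(x,y)u(y)\,dy$ with a kernel that is smooth in $y$ and satisfies
\[
\kappa(x,y)=0\ \text{ for }|x-y|>Ch_j,\qquad|\partial_y^\alpha\kappa(x,y)|\le C_\alpha h_j^{-n-|\alpha|},
\]
with constants independent of $j$. Sums and products of such operators are $j$-local. Both $L$ and $L^*$ are uniformly bounded on $L^q$, $1\le q\le\infty$. Moreover, $L^*g$ is smooth, and each derivative costs a factor $h_j^{-1}$. A \emph{commuting projector} onto $V_j$ is a family of projectors $Q$ from $L^2$ onto $V_j^k$, $0\le k\le n$, with $dQu=Qdu$ for all $u\in X^k$.

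If $Q$ is a $j$-local projector onto $V_j$ and $u\in V(\T)$, then $u-Qu=(\Id-Q)(u-I_ju)$. Consequently,
\begin{equation}\label{eq:supp}
\text{$\supp(u-Qu)$ lies within distance $Ch_j$ of the elements of $\T$ of generation $>j$.}
\end{equation}

\section{Main results}\label{sec:main}

\subsection{A commuting projector that respects all bisection meshes}

\begin{theorem}[Invariance of all adaptive spaces and preservation of integrals]\label{thm:Q}
There is $j_*\ge0$ such that for each $j\ge j_*$, there is a $j$-local commuting projector $Q_j$ onto $V_j$ with
\begin{align}
Q_jV^k(\T)&\subset V^k(\T)&&\text{for all }\T\in\TT,\label{eq:Qinv}\\
\int_\Omega Q_ju&=\int_\Omega u&&\text{whenever }\dist(\supp u,\partial\Omega)>Ch_j.\label{eq:Qmom}
\end{align}
Here and below, forms are integrated componentwise.
\end{theorem}

The mesh $\T$ in \eqref{eq:Qinv} may be coarser than $\T_j$ in some places and arbitrarily finer in others. Property \eqref{eq:Qmom} says that $Q_j^*$ reproduces constant forms away from the boundary.

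\subsection{One basis for all meshes}

\begin{definition}[The basis]\label{def:basis}
Let an integer $m\ge1$ be given, and set $J:=\{j_*,j_*+m,j_*+2m,\dots\}$.
\begin{enumerate}
\item For each $j\ge1$ and $a\in\V_j$, define
\[
W_a^k:=\{u\in V_j^k;\ I_{j-1}u=0,\ \supp u\subset\omega_a\}.
\]
\item Choose bases $\{\theta_\lambda\}_{\lambda\in\A_0^k}$ of $V_0^k$ and $\{\theta_\lambda\}_{\lambda\in\A_a^k}$ of $W_a^k$ as in Lemma~\ref{lem:hier} below. Indices in $\A_0^k$ have generation $0$, and indices in $\A_a^k$, $a\in\V_j$, have generation $j$. For an index $\lambda$ of generation $j$, put $h_\lambda:=h_j$. Set
\[
\A^k:=\A_0^k\cup\bigcup_a\A_a^k,\qquad\A^k(\T):=\A_0^k\cup\bigcup_{a\in\V(\T)}\A_a^k.
\]
\item Group the indices into blocks. Block $j_*$ contains the generations up to $j_*$. For $j\in J$ with $j>j_*$, block $j$ contains the generations $j-m+1,\dots,j$. Define
\begin{equation}\label{eq:psi}
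\psi_\lambda:=\theta_\lambda\ \text{ in block }j_*,\qquad\psi_\lambda:=\theta_\lambda-Q_{j-m}\theta_\lambda\ \text{ in block }j>j_*.
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}[Simultaneous stable diagonalization]\label{thm:basis}
Let $s_0\in(0,1/2)$ and $q_0\in(1,2)$, and fix $m$ sufficiently large. Then the functions $\psi_\lambda$ have a biorthogonal family $\tilde\psi_\lambda\in H^{s_0}$, and the following holds for $0\le k\le n$, with $c_\lambda:=(u,\tilde\psi_\lambda)$.
\begin{enumerate}
\item[(i)] For every $\T\in\TT$, the family $\{\psi_\lambda\}_{\lambda\in\A^k(\T)}$ is a basis of $V^k(\T)$.
\item[(ii)] There are a partition $\A^k=\E^k\cup\Hc^k\cup\C^k$ with $\Hc^k\subset\A_0^k$ and a bijection $\lambda\mapsto\lambda'$ from $\C^k$ to $\E^{k+1}$, which preserves the vertex of an index, such that
\begin{equation}\label{eq:diag}
d\psi_\lambda=h_\lambda^{-1}\psi_{\lambda'}\quad(\lambda\in\C^k),\qquad d\psi_\lambda=0\quad(\lambda\in\E^k\cup\Hc^k).
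\end{equation}
\item[(iii)] For $\lambda\in\A_a^k$, both $\psi_\lambda$ and $\tilde\psi_\lambda$ vanish outside the ball $B(a,Ch_\lambda)$. If $\dist(a,\partial\Omega)>Ch_\lambda$, then $\int_\Omega\psi_\lambda=0$.
\item[(iv)] For $|s|\le s_0$, every $u\in H^s$ equals $\sum_\lambda c_\lambda\psi_\lambda$, and
\begin{equation}\label{eq:riesz}
\|u\|_s^2\approx\sum_{\lambda\in\A^k}h_\lambda^{-2s}c_\lambda^2.
\end{equation}
A form $u\in L^2$ lies in $X^k$ if and only if the following sum is finite, and then
\begin{equation}\label{eq:rieszd}
\|du\|^2\approx\sum_{\lambda\in\C^k}h_\lambda^{-2}c_\lambda^2.
\end{equation}
\item[(v)] The family $\{\psi_\lambda\}_{\lambda\in\A^k}$ is an unconditional basis of $L^q$ for every $q\in(q_0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Role of conformity]
The theorem depends on the closure step of bisection, which gives \eqref{eq:grading}. For $n=1$ there is no closure, and the statement is false. Suppose it held for $\Omega=(0,1)$ and $k=0$, in the natural case. Let $K$ be one half of $\Omega$. The closure of $\bigcup\{V^0(\T);\,K\in\T\}$ consists of all $L^2$ functions that are polynomials of degree at most $p+1$ on $K$. This space would be the closed span of a subfamily of the basis, and so would the intersection of the two spaces belonging to the two halves. But this intersection is finite-dimensional and contains discontinuous functions, whereas all $\psi_\lambda$ are continuous.
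\end{remark}

\subsection{Divergence-free and curl-free wavelets}

\begin{theorem}[Riesz bases of kernels and ranges]\label{thm:divfree}
In the $L^2$ norm, $\{\psi_\lambda\}_{\lambda\in\E^k\cup\Hc^k}$ is a Riesz basis of $\{u\in X^k;\,du=0\}$, and $\{\psi_\lambda\}_{\lambda\in\E^k}$ is a Riesz basis of $dX^{k-1}$. For every $\T\in\TT$, the members with index in $\A^k(\T)$ are bases of $\{u\in V^k(\T);\,du=0\}$ and $dV^{k-1}(\T)$, respectively.
\end{theorem}

For $n=3$ and $k=2$ in the essential case, this is a basis of locally supported Raviart--Thomas fields for $\{\bm v\in\bm H_0(\mathrm{div},\Omega);\,\nabla{\cdot}\bm v=0\}$. For $k=1$, it is a basis of the curl-free fields. The topology of $\Omega$ enters only through the finite set $\Hc^k$.

\subsection{Projectors, errors, and matrices on all meshes}

For $\alpha\ge0$ and $\beta>0$, let $\tn u^2:=\alpha\|du\|^2+\beta\|u\|^2$. Set $w_\lambda:=\beta+\alpha h_\lambda^{-2}$ for $\lambda\in\C^k$, and $w_\lambda:=\beta$ otherwise.

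\begin{theorem}[Consequences for adaptive methods]\label{thm:adapt}
Define $\Pi_\T u:=\sum_{\lambda\in\A^k(\T)}(u,\tilde\psi_\lambda)\psi_\lambda$. The following holds with constants independent of the meshes, of their number, and of $\alpha$ and $\beta$.
\begin{enumerate}
\item[(i)] The operators $\Pi_\T$ are projectors onto $V^k(\T)$, commute with $d$, and satisfy \eqref{eq:lattice}. They are uniformly bounded in $\tn\cdot$, in $H^s$ for $|s|\le s_0$, and in $L^q$ for $q_0<q<\infty$.
\item[(ii)] For all $u\in X^k$ and $\T\in\TT$,
\begin{equation}\label{eq:tail}
\min_{v\in V^k(\T)}\tn{u-v}^2\approx\tn{u-\Pi_\T u}^2\approx\sum_{\lambda\notin\A^k(\T)}w_\lambda\,(u,\tilde\psi_\lambda)^2.
\end{equation}
\item[(iii)] For any $\T^1,\dots,\T^N\in\TT$, every $u\in V^k(\T^1\vee\dots\vee\T^N)$ can be written as $u=\sum_iu_i$ with $u_i\in V^k(\T^i)$ and $\sum_i\tn{u_i}^2\approx\tn u^2$.
\item[(iv)] For every $\T\in\TT$, the Gram matrix of $\tn\cdot^2$ in the basis $\{\psi_\lambda\}_{\lambda\in\A^k(\T)}$ is spectrally equivalent to $\mathrm{diag}(w_\lambda)$. Given the local coefficients in \eqref{eq:psi}, the map from coefficients in this basis to elementwise polynomials on $\T$, and its transpose, can be applied in $O(\#\T)$ operations.
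\end{enumerate}
\end{theorem}

In particular, a conforming Galerkin method on a bisection mesh is exactly a wavelet Galerkin method with index set $\A^k(\T)$. The equivalence in \cite{CV} expresses the best-approximation error by elementwise quantities, which change with the mesh. In \eqref{eq:tail}, all meshes share one sequence of coefficients.

\begin{remark}[Limitations]
The constants depend on $p$, and we make no claim that they are of practical size. Mixed boundary conditions are not treated. The projectors $\Pi_\T$ inherit the locality of the wavelets, which is weaker than the element-patch locality of \cite{CV}. The divergence-free wavelets are not $H^1$-conforming, so they do not give a basis of the Stokes velocity space.
\end{remark}

\section{Well-posedness of Definition~\ref{def:basis}}\label{sec:wp}

\begin{lemma}[Hierarchical splitting]\label{lem:hier}
For every $\T\in\TT$,
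\begin{equation}\label{eq:hier}
V^k(\T)=V_0^k\oplus\bigoplus_{a\in\V(\T)}W_a^k.
\end{equation}
There are bases $\theta_\lambda$ of $V_0^k$ and of the spaces $W_a^k$ that satisfy Theorem~\ref{thm:basis}(ii), with $\theta$ in place of $\psi$, and
\begin{equation}\label{eq:locriesz}
\#\A_a^k\ls1,\qquad\Big\|\sum_{\lambda\in\A_a^k}c_\lambda\theta_\lambda\Big\|^2\approx\sum_{\lambda\in\A_a^k}c_\lambda^2.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1 (one generation).} Let $u\in V_j$ with $I_{j-1}u=0$. Let $f$ be a subsimplex of $\T_{j-1}$ that is not bisected in $\T_j$. The trace of $u$ on $f$ is a trimmed polynomial form whose degrees of freedom all vanish, so it is zero. A face between two different patches is not bisected. Hence each $u1_{\omega_a}$ is conforming and lies in $W_a$. We obtain a direct sum of subcomplexes
\[
V_j=V_{j-1}\oplus\bigoplus_{a\in\V_j}W_a.
\]
The cohomology spaces of $V_j$ and $V_{j-1}$ have the same dimensions, so each $W_a$ is exact.

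\emph{Step 2 (proof of \eqref{eq:hier}).} Clearly $W_a\subset V(\T)$ for $a\in\V(\T)$. Conversely, let $u\in V(\T\wedge\T_j)$. Then $I_{j-1}u\in V(\T\wedge\T_{j-1})$ by \eqref{eq:Iinv}. If $a\in\V_j\setminus\V(\T)$, then $u$ is a polynomial on each element in the patch of $a$, so $u-I_{j-1}u$ vanishes on $\omega_a$. Step~1 and induction on $j$ give \eqref{eq:hier}.

\emph{Step 3 (bases).} In a finite-dimensional complex, choose in each degree a basis of a complement of the kernel of $d$. These are the indices in $\C^k$. Their derivatives form a basis of the range, indexed by $\E^{k+1}$. Complete the basis of the range to one of the kernel by indices in $\Hc^{k+1}$, and likewise in degree zero. This treats $V_0$. For the exact complexes $W_a$, no indices of the last kind occur.

By shape regularity, patches with a marked edge have finitely many combinatorial types. Choose such a basis on one reference patch of each type. Piecewise affine pullback preserves $d$, the trimmed spaces, and the canonical projectors, and hence the spaces $W_a$. Pull the reference bases back to $\omega_a$, $a\in\V_j$, and multiply the $k$-forms by $h_j^{k-n/2}$. Scaling gives \eqref{eq:locriesz} and $d\theta_\lambda=h_j^{-1}\theta_{\lambda'}$.
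\end{proof}

\section{Proof of Theorem~\ref{thm:Q}}\label{sec:Q}

Lemma~\ref{lem:base} in Appendix~\ref{app} gives a $j$-local commuting projector $S_j$ onto $V_j$ for all large $j$. We modify it twice, first to obtain \eqref{eq:Qinv} and then to obtain \eqref{eq:Qmom}. The threshold $j_*$ is increased finitely many times on the way.

\begin{lemma}[Invariance]\label{lem:inv}
For a sufficiently large fixed integer $c$, the operator $Q:=I_jS_{j+c}$ is a $j$-local commuting projector onto $V_j$ that satisfies \eqref{eq:Qinv}.
\end{lemma}

\begin{proof}
Only \eqref{eq:Qinv} needs proof. Let $u\in V(\T)$ and $e:=u-S_{j+c}u$, so that $Qu=I_ju-I_je$. The first term lies in $V(\T)$ by \eqref{eq:Iinv}.

Consider a degree of freedom of $V_j$ that does not vanish on $e$, with subsimplex $f$ and dual basis function $\varphi$. By \eqref{eq:supp}, some element of $\T$ of generation $>j+c$ lies within distance $Ch_{j+c}$ of $f$, with $C$ independent of $c$. Let $K\in\T_j$ contain $f$. If $K$ were contained in an element $K'$ of $\T$, then \eqref{eq:grading} would give $h_j\ls h_{K'}\ls h_{j+c}$. This is impossible for large $c$. Thus $\T$ resolves every element in the support of $\varphi$, and $\varphi\in V(\T)$. Hence $I_je\in V(\T)$.
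\end{proof}

The second modification uses lowest-order forms with prescribed integrals. They must exist on an arbitrary vertex patch.

\begin{lemma}[Forms with prescribed integral]\label{lem:vertex}
Let $\T\in\TT$, let $b$ be an interior vertex of $\T$, and let $h$ be the diameter of the union of the elements containing $b$. For every constant $k$-form $\gamma$, there is $\eta\in V^k(\T)$, supported in this union, with
\[
\int_\Omega\eta=\gamma,\qquad\int_\Omega d\eta=0,\qquad\|\eta\|_{L^\infty}+h\|d\eta\|_{L^\infty}\ls h^{-n}|\gamma|.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the hat function of $b$, and let $\iota$ denote contraction with the vector $x-b$. Set
\[
\eta_0:=\chi\gamma-\frac1{k+1}\,d(\chi\,\iota\gamma).
\]
The forms $\chi\gamma$ and $\chi\,\iota\gamma$ are Lipschitz and vanish on $\partial\Omega$. Hence $\eta_0\in X^k$, $\int_\Omega\eta_0=(\int_\Omega\chi)\gamma$, and $\int_\Omega d\eta_0=0$. On each element containing $b$, we have $d\iota\gamma=k\gamma$ and $\iota\,d\chi=\chi-1$, so that
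\[
(k+1)\eta_0=\chi\gamma-d\chi\wedge\iota\gamma=\gamma+\iota(d\chi\wedge\gamma)\in\mathcal P_1^-\Lambda^k.
\]
Take $\eta:=\eta_0/\int_\Omega\chi$.
\end{proof}

We say that a $j$-local operator $Q$ has \emph{property $M_k$} if $Q^*\gamma=\gamma$ at distance more than $Ch_j$ from $\partial\Omega$, for all constant $k$-forms $\gamma$. This is \eqref{eq:Qmom} in degree $k$.

\begin{lemma}[Correction of the integrals]\label{lem:mom}
Let $Q$ be a $j$-local commuting projector onto $V_j$ that satisfies \eqref{eq:Qinv}. Then $Q$ has property $M_n$. If $k<n$ and $Q$ has properties $M_{k+1},\dots,M_n$, then there is a $j$-local commuting projector $Q'$ onto $V_j$ that satisfies \eqref{eq:Qinv} and has properties $M_k,\dots,M_n$.
\end{lemma}

\begin{proof}
In this proof, \emph{interior} means at distance more than $Ch_j$ from $\partial\Omega$, where $C$ is increased finitely many times.

\emph{Step 1 (top degree).} If $u$ is smooth with interior support, then $Qu$ has compact support in $\Omega$. For smooth $g$, we get $(Q^*g,du)=(g,dQu)=(Q^*\delta g,u)$. Thus
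\begin{equation}\label{eq:adj}
\delta Q^*g=Q^*\delta g\qquad\text{in the interior.}
\end{equation}
For a constant $n$-form $\gamma$, it follows that $Q^*\gamma$ is constant on each interior element $K\in\T_j$. Since $1_K\gamma\in V_j^n$, we have $(Q^*\gamma,1_K\gamma)=(\gamma,1_K\gamma)$. So this constant is $\gamma$, which proves $M_n$.

\emph{Step 2 (a small potential for the defect).} Let $\gamma_i$ be an orthonormal basis of the constant $k$-forms. Set
\[
b_i:=-\frac1{n-k}\Big(\sum_{l=1}^nx_l\,dx_l\Big)\wedge\gamma_i,\qquad\beta_i:=(\Id-Q^*)b_i.
\]
Then $\delta b_i=\gamma_i$. By $M_{k+1}$, we may subtract any constant from $b_i$ without changing $\beta_i$ in the interior. Near a given interior point $y$, we subtract $b_i(y)$. Together with \eqref{eq:adj}, this gives
\begin{equation}\label{eq:beta}
|\partial^\alpha\beta_i|\ls h_j^{1-|\alpha|},\qquad\delta\beta_i=(\Id-Q^*)\gamma_i\qquad\text{in the interior.}
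\end{equation}

\emph{Step 3 (the correction).} Take a smooth partition of unity $\{\zeta_z\}$ on $\R^n$ that belongs to a grid of width $h_j$. Keep only the functions supported at distance more than $C_1h_j$ from $\partial\Omega$. For each of them, choose $K_z\in\T_{j-c'}$ that meets $\supp\zeta_z$. The integer $c'$ is fixed in Step~4. After that, $C_1$ is taken so large that \eqref{eq:beta} holds on $\supp\zeta_z$ and $K_z$ does not touch $\partial\Omega$.

Apply Lemma~\ref{lem:vertex} on the mesh $\T[K_z]$ at a vertex of $K_z$. This gives $\eta_{z,i}\in V^k(\T[K_z])\subset V_j^k$ with $\int_\Omega\eta_{z,i}=\gamma_i$. Its support has diameter comparable to $h_{j-c'}$. For $(k+1)$-forms $v$ and $k$-forms $w$ in $L^2$, define
\[
Gv:=\sum_{z,i}(v,\zeta_z\beta_i)\,\eta_{z,i},\qquad G'w:=\sum_{z,i}\big(w,\delta(\zeta_z\beta_i)\big)\,\eta_{z,i}.
\]
Then $G'w=Gdw$ for $w\in X^k$. By \eqref{eq:beta} and Lemma~\ref{lem:vertex}, $dG$ and $G'$ are $j$-local. Set
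\[
Q':=Q+G'(\Id-Q)\ \text{ in degree }k,\qquad Q':=Q+dG(\Id-Q)\ \text{ in degree }k+1,
\]
and $Q':=Q$ in the other degrees. The operator $Q'$ is $j$-local, maps into $V_j$, and is the identity on $V_j$. It commutes with $d$ because $dG'=dGd$ and $G'd=0$.

\emph{Step 4 (invariance).} Let $u\in V(\T)$ and $w:=u-Qu$. The index $z$ contributes to $Gw$ or $G'w$ only if $\supp\zeta_z$ meets $\supp w$. By \eqref{eq:supp}, an element of $\T$ of generation $>j$ then lies within distance $Ch_j$ of $K_z$, with $C$ independent of $c'$ and $C_1$. If $K_z$ were contained in an element of $\T$, then \eqref{eq:grading} would give $h_{j-c'}\ls h_j$. We fix $c'$ so large that this is impossible. Then $\T$ resolves $K_z$ and therefore refines $\T[K_z]$. Hence $\eta_{z,i}$ and $d\eta_{z,i}$ lie in $V(\T)$, and so does $Q'u$.

\emph{Step 5 (integrals).} Property $M_{k+1}$ persists because $\int_\Omega d\eta_{z,i}=0$, and the higher degrees are unchanged. Let $u$ be a $k$-form supported so far from $\partial\Omega$ that $\sum_z\zeta_z=1$ near the support of $w:=u-Qu$. By \eqref{eq:beta} and $Qw=0$,
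\[
(G'w,\gamma_i)=(w,\delta\beta_i)=(w-Qw,\gamma_i)=(w,\gamma_i).
\]
Since $u-Q'u=w-G'w$, this proves $M_k$.
\end{proof}

Theorem~\ref{thm:Q} follows from Lemma~\ref{lem:inv} and from Lemma~\ref{lem:mom}, applied for $k=n-1,\dots,0$.\qed

\section{Proof of Theorem~\ref{thm:basis}}\label{sec:basis}

Fix exponents $s_0<\tau<\sigma<1/2$, and let $q_0'$ be the conjugate exponent of $q_0$.

\begin{lemma}[Estimates for $Q_j$ and its adjoint]\label{lem:est}
For $j\ge j_*$ and $g\in H^\sigma$,
\begin{equation}\label{eq:est}
\|g-Q_jg\|+\|g-Q_j^*g\|\ls h_j^\sigma\|g\|_\sigma,\qquad\|Q_j^*g\|_\sigma\ls\min\{\|g\|_\sigma,\ h_j^{-\sigma}\|g\|\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in H^1_0$, extended by zero, and let $K\in\T_j$. We claim that
\[
\|g-Q_jg\|_{L^2(K)}+\|g-Q_j^*g\|_{L^2(K)}+h_j\|\nabla Q_j^*g\|_{L^2(K)}\ls h_j\|\nabla g\|_{L^2(B_K)}
\]
for a ball $B_K\supset K$ of radius $Ch_j$. If $K$ is far from $\partial\Omega$, then $Q_j$ reproduces constants on $K$, and so does $Q_j^*$ by \eqref{eq:Qmom}. The claim follows from $j$-locality and the Poincar\'e inequality. Otherwise, $g$ vanishes on a fixed fraction of $B_K$, and the Friedrichs inequality applies instead. Sum over $K$. By $j$-locality, we also have $\|Q_jg\|+\|Q_j^*g\|+h_j\|\nabla Q_j^*g\|\ls\|g\|$ for all $g\in L^2$. Interpolation with \eqref{eq:interp} gives \eqref{eq:est}.
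\end{proof}

\begin{lemma}[Nested projectors]\label{lem:nested}
Let $m$ be sufficiently large. For $j\in J$, the limit
\[
P_j:=\lim_{N\to\infty}Q_jQ_{j+m}\cdots Q_{j+Nm}
\]
exists in the $L^2$ operator norm. It is a commuting projector onto $V_j$, uniformly bounded on $L^2$ and $L^{q_0}$, and $P_ju(x)$ depends only on $u$ in $B(x,Ch_j)$. Moreover, $P_j=Q_j$ on $V_{j+m}$, $P_jP_{j'}=P_{\min\{j,j'\}}$, and
\begin{equation}\label{eq:JB}
\|g-P_jg\|+\|g-P_j^*g\|\ls h_j^\sigma\|g\|_\sigma,\qquad\|P_j^*g\|_\tau\ls h_j^{-\tau}\|g\|.
\end{equation}
\end{lemma}

\begin{proof}
Set $\vartheta:=2^{-m/n}$, so that $h_{j+Nm}=\vartheta^Nh_j$. The increments of the adjoint products are
\[
Z_N:=(Q_{j+Nm}^*-\Id)\,Q_{j+(N-1)m}^*\cdots Q_j^*,\qquad N\ge1.
\]
By Lemma~\ref{lem:est} and locality, there is a constant $A$, \emph{independent of $m$}, such that
\begin{align*}
\|Z_Ng\|&\le A^{N+1}\vartheta^{N\sigma}\min\{h_j^\sigma\|g\|_\sigma,\ \|g\|\},\\
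\|Z_Ng\|_\sigma&\le A^{N+1}h_j^{-\sigma}\|g\|,\qquad\|Z_Ng\|_{L^\infty}\le A^{N+1}\|g\|_{L^\infty}.
\end{align*}
Interpolation gives
\[
\|Z_Ng\|_\tau\ls A^{N+1}\vartheta^{N(\sigma-\tau)}h_j^{-\tau}\|g\|,\qquad\|Z_Ng\|_{L^{q_0'}}\ls A^{N+1}\vartheta^{2N\sigma/q_0'}\|g\|_{L^{q_0'}}.
\]
Choose $m$ so large that $A\vartheta^{\sigma-\tau}\le1/2$ and $A\vartheta^{2\sigma/q_0'}\le1/2$. Then $P_j^*=Q_j^*+\sum_{N\ge1}Z_N$ converges in all the operator norms needed. This proves the existence of $P_j$, its bounds on $L^2$ and $L^{q_0}$, and the two estimates for $P_j^*$ in \eqref{eq:JB}.

Each finite product is a commuting projector onto the finite-dimensional space $V_j$, and so is the limit. The radii of dependence add up to $\sum_NCh_{j+Nm}\ls h_j$. Since $g-P_jg=(\Id-P_j)(g-Q_jg)$, the remaining estimate in \eqref{eq:JB} follows from \eqref{eq:est}. Finally, $P_j=Q_jP_{j+m}$. Hence $P_j=Q_j$ on $V_{j+m}$ and $P_jP_{j+m}=P_j$, while $P_{j+m}P_j=P_j$ because $V_j\subset V_{j+m}$.
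\end{proof}

From now on, $m$ is fixed and constants may depend on it. Set $\Delta_{j_*}:=P_{j_*}$, and $\Delta_j:=P_j-P_{j-m}$ for the other $j\in J$. These are projectors with $\Delta_j\Delta_{j'}=0$ for $j\ne j'$.

\begin{lemma}[Splitting into blocks]\label{lem:split}
If $w$ lies in the range of $\Delta_j$ or of $\Delta_j^*$, then
\begin{equation}\label{eq:freq}
\|w\|_s\ls h_j^{-s}\|w\|,\qquad|s|\le\tau.
\end{equation}
For $|s|\le s_0$, every $u\in H^s$ equals $\sum_{j\in J}\Delta_ju$, and $\|u\|_s^2\approx\sum_{j\in J}h_j^{-2s}\|\Delta_ju\|^2$.
\end{lemma}

\begin{proof}
For $s=\tau$, \eqref{eq:freq} follows from \eqref{eq:inverse} for the range of $\Delta_j$, and from \eqref{eq:JB} for the range of $\Delta_j^*$. If $j>j_*$, then $P_{j-m}w=0$ or $P_{j-m}^*w=0$, respectively. Thus \eqref{eq:JB} gives $|(w,g)|\ls h_j^\sigma\|w\|\|g\|_\sigma$, which is \eqref{eq:freq} for $s=-\sigma$. For $j=j_*$, this bound is trivial. Interpolation gives the intermediate exponents.

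Let $|s|\le s_0$ and $\varepsilon:=\tau-s_0$. Let finitely many $w_j$ lie in the ranges of the $\Delta_j$, or all in those of the $\Delta_j^*$. For $j\le j'$, their $H^s$ scalar product is at most
\[
\|w_j\|_{s+\varepsilon}\|w_{j'}\|_{s-\varepsilon}\ls(h_{j'}/h_j)^\varepsilon\;h_j^{-s}\|w_j\|\;h_{j'}^{-s}\|w_{j'}\|.
\]
Summation yields
\begin{equation}\label{eq:upper}
\Big\|\sum_jw_j\Big\|_s^2\ls\sum_jh_j^{-2s}\|w_j\|^2.
\end{equation}
Conversely, apply \eqref{eq:upper} with $-s$ and the adjoint ranges. For finite sums, we get
\[
\sum_jh_j^{-2s}\|\Delta_ju\|^2=\Big(u,\sum_jh_j^{-2s}\Delta_j^*\Delta_ju\Big)\ls\|u\|_s\Big(\sum_jh_j^{-2s}\|\Delta_ju\|^2\Big)^{1/2}.
\]
So $\sum_j\Delta_j$ defines a bounded operator on $H^s$. By \eqref{eq:JB}, it is the identity on the dense subspace $H^\sigma$, and hence on $H^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
\emph{Step 1 (one block).} The hierarchical expansion of $u\in V_j$ is found by applying $I_{j-1},I_{j-2},\dots$ in turn. Each $I_{i-1}$ acts elementwise and is uniformly $L^2$-bounded on $V_i$. A block contains a bounded number of generations. Hence \eqref{eq:locriesz} shows that the $\theta_\lambda$ of block $j$ are a uniformly $L^2$-stable basis of their span $N_j$. For $j>j_*$, it also shows that the splitting $V_j=V_{j-m}\oplus N_j$ is uniformly stable. Moreover, the coefficient of $\theta_\lambda$, $\lambda\in\A_a^k$, is bounded by $C\|u\|_{L^2(\omega_a)}$.

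For $j>j_*$, the range of $\Delta_j$ is $V_j\cap\ker Q_{j-m}$, by Lemma~\ref{lem:nested}. The operator $\Id-Q_{j-m}$ maps $N_j$ bijectively onto this space, and its inverse is the projection onto $N_j$ along $V_{j-m}$. Therefore the $\psi_\lambda$ of block $j$ are a uniformly $L^2$-stable basis of the range of $\Delta_j$. The same is true for $j=j_*$.

For $\lambda$ in block $j$, define $(u,\tilde\psi_\lambda)$ as the coefficient of $\theta_\lambda$ in the hierarchical expansion of $P_ju$. Then $\tilde\psi_\lambda$ lies in the range of $P_j^*$, which is contained in $H^\tau$. For $j>j_*$, both $P_{j-m}u$ and $\psi_\lambda-\theta_\lambda$ lie in $V_{j-m}$. Hence, for all $j\in J$,
\begin{equation}\label{eq:block}
\Delta_ju=\sum_{\lambda\text{ in block }j}(u,\tilde\psi_\lambda)\psi_\lambda.
\end{equation}
This gives biorthogonality.

\emph{Step 2 (claims (i)--(iii)).} If $\lambda\in\A^k(\T)$, then $\theta_\lambda\in V^k(\T)$, and so $\psi_\lambda\in V^k(\T)$ by \eqref{eq:Qinv}. These functions are linearly independent, and by \eqref{eq:hier} their number is the dimension of $V^k(\T)$. This proves (i). Claim (ii) is inherited from the $\theta_\lambda$, since $\lambda$ and $\lambda'$ lie in the same block and $Q_{j-m}$ commutes with $d$. Claim (iii) follows from the locality of $Q_{j-m}$ and $P_j$ and from \eqref{eq:Qmom}.

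\emph{Step 3 (claim (iv)).} Lemma~\ref{lem:split} and Step~1 give \eqref{eq:riesz}. If $u\in X^k$, then
\[
P_jdu=dP_ju=\sum_\lambda h_\lambda^{-1}c_\lambda\psi_{\lambda'},
\]
where the sum runs over the $\lambda\in\C^k$ of generation at most $j$. Letting $j\to\infty$ and using \eqref{eq:riesz} with $s=0$, we obtain \eqref{eq:rieszd}. Conversely, if the sum in \eqref{eq:rieszd} is finite, then $P_ju\in X^k$ converges in the graph norm, and $u\in X^k$.

\emph{Step 4 (claim (v)).} We interpolate between $L^2$ decay and a uniform $L^q$ bound, in the manner of \cite{DRF}. Let $|\epsilon_\lambda|\le1$, with finitely many nonzero, and set
\[
M_ju:=\sum_{\lambda\text{ in block }j}\epsilon_\lambda(u,\tilde\psi_\lambda)\psi_\lambda.
\]
The span of the $\psi_\lambda$ is dense in $L^q$. It therefore suffices to bound $\sum_jM_j$ on $L^q$, uniformly in $\epsilon$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator. We have $\|\psi_\lambda\|_{L^\infty}\ls h_\lambda^{-n/2}$. Step~1, the inverse inequality, and the locality and $L^{q_0}$ bound of $P_j$ thus give
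\[
|M_ju|\ls\big(\mathcal M|u|^{q_0}\big)^{1/q_0}.
\]
Let $D_j$, $j\in J$, be the martingale differences of the partitions $\T_j$, $j\in J$, where $D_{j_*}$ is the elementwise mean on $\T_{j_*}$. Set $D_j:=0$ for $j\notin J$. Then $|D_ju|\ls\mathcal M|u|$. The range of $D_j$ also satisfies \eqref{eq:freq}, by \eqref{eq:inverse} and the Poincar\'e inequality. Since $M_j=\Delta_jM_j\Delta_j$, duality between $H^\tau$ and $H^{-\tau}$ gives
\[
\|D_{j+l}M_j\|_{L^2\to L^2}+\|M_jD_{j+l}\|_{L^2\to L^2}\ls2^{-\tau|l|/n}.
\]
Write $\sum_jM_j=\sum_{l,l'\in m\mathbb Z}U_{l,l'}$ with $U_{l,l'}:=\sum_jD_{j+l}M_jD_{j+l'}$. By the orthogonality of the $D_j$, the $L^2$ norm of $U_{l,l'}$ is at most $C2^{-\tau(|l|+|l'|)/(2n)}$.

For $1<r<\infty$, Burkholder's inequality \cite{Bur} and the Fefferman--Stein inequality \cite{FS} state that
\[
\|u\|_{L^r}\approx\Big\|\Big(\sum_j|D_ju|^2\Big)^{1/2}\Big\|_{L^r},\qquad
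\Big\|\Big(\sum_j(\mathcal Mf_j)^t\Big)^{1/t}\Big\|_{L^r}\ls\Big\|\Big(\sum_j|f_j|^t\Big)^{1/t}\Big\|_{L^r}\quad(1<t<\infty).
\]
Combine the first with the pointwise bounds above, and apply the second with $t=2$ and $t=2/q_0$. This shows that $U_{l,l'}$ is bounded on $L^r$ for every $r\in(q_0,\infty)$, uniformly in $l$, $l'$, and $\epsilon$. Given $q\ne2$, choose such an $r$ with $q$ strictly between $2$ and $r$. By interpolation, the $L^q$ norms of the $U_{l,l'}$ decay geometrically in $|l|+|l'|$, and so they are summable.
\end{proof}

\section{Proof of Theorems~\ref{thm:divfree} and~\ref{thm:adapt}}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:divfree}]
By \eqref{eq:rieszd}, a form $u\in L^2$ lies in $X^k$ with $du=0$ exactly when $c_\lambda=0$ for all $\lambda\in\C^k$. By \eqref{eq:diag}, the expansion of any $dv$ involves only indices in $\E^k$. Conversely, if $(c_{\lambda'})_{\lambda'\in\E^k}$ is square summable, then
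\[
\sum_{\lambda'\in\E^k}c_{\lambda'}\psi_{\lambda'}=d\sum_{\lambda\in\C^{k-1}}h_\lambda c_{\lambda'}\psi_\lambda,
\]
and the last sum lies in $X^{k-1}$ by Theorem~\ref{thm:basis}(iv). The Riesz property is \eqref{eq:riesz}. The discrete statements follow in the same way from Theorem~\ref{thm:basis}(i), because $\lambda$ and $\lambda'$ belong to the same vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adapt}]
By \eqref{eq:riesz} and \eqref{eq:rieszd},
\begin{equation}\label{eq:energy}
\tn u^2\approx\sum_{\lambda\in\A^k}w_\lambda c_\lambda^2,
\end{equation}
uniformly in $\alpha$ and $\beta$. Moreover, $\A^k(\T\wedge\T')=\A^k(\T)\cap\A^k(\T')$ and $\A^k(\T\vee\T')=\A^k(\T)\cup\A^k(\T')$.

\emph{Step 1 (claims (i)--(iii)).} The operator $\Pi_\T$ restricts the coefficients to $\A^k(\T)$, so (i) follows from Theorem~\ref{thm:basis}. For $v\in V^k(\T)$, the coefficients of $u-v$ and $u$ agree outside $\A^k(\T)$. Thus \eqref{eq:energy} gives (ii). For (iii), assign each index to the first mesh $\T^i$ with $\lambda\in\A^k(\T^i)$, let $u_i$ be the corresponding partial sum, and use \eqref{eq:energy}.

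\emph{Step 2 (claim (iv)).} The spectral equivalence is \eqref{eq:energy}. To evaluate $\sum_{\lambda\in\A^k(\T)}c_\lambda\psi_\lambda$, sweep through the generations $j$, and store a partial sum as elementwise polynomials on $\T\wedge\T_j$. To pass from $j-1$ to $j$, bisect the patch of each $a\in\V(\T)\cap\V_j$ and add the terms $c_\lambda\theta_\lambda$, $\lambda\in\A_a^k$. This costs $O(1)$ operations per vertex. When $j\in J$, subtract in addition $c_\lambda Q_j\theta_\lambda$ for all $\lambda\in\A^k(\T)$ in block $j+m$. By \eqref{eq:Qinv}, this function lies in $V(\T\wedge\T_j)$. Its support has diameter at most $Ch_j$ and so meets $O(1)$ elements of $\T\wedge\T_j$. The total cost is $O(\#\T)$. Running the transposed operations in reverse order gives the transpose.
\end{proof}

\appendix
\section{A local commuting projector with a smooth kernel}\label{app}

We need a projector of the type constructed in \cite{FW,AG}, with the additional property that its kernel is smooth in the second variable. We obtain it from the smoothed interpolation of \cite{Sch,CW,EG} by a local homotopy correction.

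\begin{lemma}[Auxiliary projector]\label{lem:base}
For all sufficiently large $j$, there is a $j$-local commuting projector $S_j$ onto $V_j$.
\end{lemma}

\begin{proof}
\emph{Step 1 (smoothing).} A Lipschitz domain has a smooth vector field that is uniformly transversal to its boundary, see \cite[Section~2]{EG}. Consequently, there are $\nu\in C_c^\infty(\R^n;\R^n)$ and $\varepsilon>0$ such that for $0<t\le\varepsilon$ and $|z|\le\varepsilon$, the maps
\[
F_{t,z}(x):=x+t(\nu(x)+z)
\]
are diffeomorphisms with the following property. In the natural case, $F_{t,z}(\overline\Omega)\subset\Omega$. In the essential case, $F_{t,z}(\partial\Omega)\cap\overline\Omega=\emptyset$, and we extend forms by zero. Take $\varrho\in C_c^\infty(B(0,\varepsilon))$ with integral one, and define
\begin{align*}
(R_tu)_x(\xi_1,\dots,\xi_k)&:=\int\varrho(z)\,u_{F_{t,z}(x)}(DF_{t,z}\xi_1,\dots,DF_{t,z}\xi_k)\,dz,\\
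(A_tu)_x(\xi_2,\dots,\xi_k)&:=\int\varrho(z)\,u_{F_{t,z}(x)}(\nu(x)+z,DF_{t,z}\xi_2,\dots,DF_{t,z}\xi_k)\,dz.
\end{align*}
Both forms are smooth on $\overline\Omega$ and bounded by the supremum of $|u|$ within distance $Ct$. In the essential case, they vanish on $\partial\Omega$. The substitution $y=F_{t,z}(x)$ shows that $R_{h_j}$ is $j$-local for $h_j\le\varepsilon$, and then so is $I_jR_{h_j}$. On $X^k$, we have $dR_t=R_td$ and, by Cartan's homotopy formula,
\begin{equation}\label{eq:cartan}
R_{h_j}u-R_{t_0}u=\int_{t_0}^{h_j}(dA_tu+A_tdu)\,dt,\qquad0<t_0<h_j.
\end{equation}

\emph{Step 2 (a discrete homotopy).} Let $u\in V_j$, and let $x$ lie in the relative interior of a subsimplex $f$ of $\T_j$. For small $t$, the point $F_{t,z}(x)$ lies in an element containing $f$. The only exception is the essential case with $f\subset\partial\Omega$, where it lies outside $\Omega$. All these pieces of $u$ have the same trace on $f$, and $DF_{t,z}\to\Id$. By dominated convergence, $I_jR_tu\to u$ as $t\to0$. Apply $I_j$ to \eqref{eq:cartan} and let $t_0\to0$. We obtain
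\begin{equation}\label{eq:homotopy}
I_jR_{h_j}u-u=dHu+Hdu\quad\forall u\in V_j,\qquad H:=\int_0^{h_j}I_jA_t\,dt.
\end{equation}
The operator $H$ maps $V_j^k$ to $V_j^{k-1}$, and $|Hu|$ is bounded by $Ch_j$ times the supremum of $|u|$ within distance $Ch_j$.

\emph{Step 3 (correction).} Let $\varphi_i$ be the basis of $V_j$ dual to the degrees of freedom. For each $i$, choose a smooth form $g_i$ with $(g_i,\varphi_{i'})=\delta_{ii'}$, compactly supported inside one element in the support of $\varphi_i$, by scaling from the reference simplex. Set
\[
Eu:=\sum_i(u,g_i)\varphi_i,\qquad E'u:=\sum_i(u,\delta g_i)\varphi_i.
\]
Then $E$ and $h_jE'$ are $j$-local, $E$ is the identity on $V_j$, and $E'=Ed$ on $X^k$. Define
\[
S_j:=I_jR_{h_j}-dHE-HE'.
\]
By Step~2 and the inverse inequality, $S_j$ is $j$-local. It maps into $V_j$, and it is the identity on $V_j$ by \eqref{eq:homotopy}. Finally, for $u\in X^k$, both $dS_ju$ and $S_jdu$ equal $I_jR_{h_j}du-dHEdu$.
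\end{proof}

\end{document}
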